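\documentclass{amsart}
\usepackage[margin=25mm]{geometry}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\bc}{\mathbb{C}}
\newcommand{\bp}{\mathbb{P}}
\newcommand{\bq}{\mathbb{Q}}
\newcommand{\mb}{\overline{\mathcal M}}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\dd}{\mathbf d}
\newcommand{\ee}{\mathbf e}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Ob}{Ob}

\begin{document}

\title{Gromov-Witten invariants of Fano manifolds and intersection numbers on the moduli space of curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14N35; 14J45; 14H10}

\begin{abstract}
We prove that intersection numbers of $\psi$ classes on the moduli space of curves govern the asymptotics of the stationary Gromov-Witten generating functions of every Fano manifold, in every genus. For Fano manifolds that satisfy Gamma conjecture I we also find the large degree asymptotics of the individual invariants, including non-stationary ones.
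\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

By comparing the Gromov-Witten invariants of $\bp^1$ with Eynard-Orantin invariants, Norbury and Scott \cite{NS} found the intersection numbers of $\psi$ classes on $\mb_{g,n}$ in the large degree limit, for $g\leq1$. Their comparison was proved in all genera in \cite{DOSS}. Norbury \cite{Nor} obtained the same asymptotics for projective spaces and suggested that his results might extend to Fano manifolds. In this paper we show that these intersection numbers appear for every Fano manifold.

Let $X$ be a complex Fano manifold of dimension $N\geq 1$. Write $\langle\cdots\rangle^g$ for its connected genus $g$ invariants summed over all curve classes, which is a finite sum. Define
\[
F^g_n(t_1,\dots,t_n)=\sum_{\mathbf b}\Big\langle\prod_{i=1}^n\tau_{b_i}(\pt)\Big\rangle^g\prod_{i=1}^nt_i^{b_i},\qquad
P^g_n(t_1,\dots,t_n)=\int_{\mb_{g,n}}\prod_{i=1}^n\frac1{1-t_i\psi_i}.
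\]
The polynomial $P^g_n$ is homogeneous of degree $3g-3+n$ and does not depend on $X$.

\begin{theorem}\label{th:main}
Let $X$ be any Fano manifold. Quantum multiplication by $c_1(X)$ has an eigenvalue $T>0$ with the following property. For all $g\geq0$ and $n\geq1$ with $2g-2+n>0$ there is a constant $C^g_n>0$ such that
\[
F^g_n(t_1,\dots,t_n)\sim C^g_n\,P^g_n(t_1,\dots,t_n)\prod_{i=1}^nt_i^{-N/2}e^{Tt_i}\qquad\text{as }\min_it_i\to+\infty .
\]
\end{theorem}

No mirror, torus action or semisimplicity is assumed. For semisimple quantum cohomology, the classification of Givental and Teleman \cite{Tel} gives a local Eynard-Orantin recursion \cite{DOSS,Mil}, and this produces $P^g_n$ at each branch point. For a general Fano manifold one does not have this recursion, and it is already a problem to show that $F^g_n\neq0$. The argument of Koll\'ar and Ruan \cite{KolL,Rua} gives a non-zero invariant with one point insertion, and two point insertions on threefolds are studied in \cite{Voi,Tia}. Theorem~\ref{th:main} gives positive invariants of arbitrarily large degree, in every genus and with any number of point insertions.

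Theorem~\ref{th:main} concerns generating functions. We obtain the asymptotics of individual invariants only under a hypothesis in genus zero. This hypothesis also determines the constants and allows non-stationary insertions. Write $c_1=c_1(X)$, let $\rho$ be the index of $X$, and let $\widehat\Gamma_X=\prod\Gamma(1+\delta_j)$, where the $\delta_j$ are the Chern roots of $T_X$.

\begin{theorem}\label{th:gamma}
Suppose that $X$ satisfies Property $\mathcal O$ and Gamma conjecture I of \cite{GGI}. There is a constant $\kappa\neq0$ such that, for $2g-2+n>0$ and $\gamma_i\in H^{2p_i}(X)$ with $\int_X\gamma_ic_1^{N-p_i}\neq0$,
\[
\Big\langle\prod_{i=1}^n\tau_{b_i}(\gamma_i)\Big\rangle^g\sim
\rho\,\kappa^{2-2g-n}\,P^g_n\Big(\frac{b_1}T,\dots,\frac{b_n}T\Big)
\prod_{i=1}^n\int_X\frac{\gamma_i\,\widehat\Gamma_X\,T^{s_i+c_1}}{(2\pi)^{N/2}\,\Gamma(1+s_i+c_1)} .
\]
Here $s_i=b_i+p_i-N/2$, and $\min b_i\to\infty$ subject to $\sum(b_i+p_i)\equiv(N-3)(1-g)+n \bmod\rho$.
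\end{theorem}

The hypothesis holds for all flag varieties $G/P$, Fano complete intersections in projective space, del Pezzo surfaces and Fano threefolds of Picard rank one. It fails for some toric manifolds. See \cite{GHI} for these facts and their sources. The genus zero one-point asymptotics are studied in \cite{GGI,Hau}.

The difficulty in Theorem~\ref{th:main} is that obstructed curves contribute to virtual classes with unknown signs and multiplicities. Following Givental and Braverman \cite{Giv,Bra}, we express the invariants as equivariant volumes of spaces of based maps. We then allow the maps to have nilpotent poles at the base points. The relevant singularities of the resulting spaces do not depend on the degree. This is a variant of the finite dimensional models for arc spaces of Grinberg, Kazhdan and Drinfeld \cite{GK,Dri}. It lets us show that the obstructed components are smaller than the main component by a factor $1/t$.

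Section~\ref{sec:GW} recalls the facts on Gromov-Witten invariants that we use and states the main estimate. Section~\ref{sec:thick} constructs the thickened spaces and describes their singularities, and Section~\ref{sec:vol} bounds volumes on them. Theorem~\ref{th:main} is proved in Section~\ref{sec:proof}. Section~\ref{sec:gamma} proves Theorem~\ref{th:gamma} and is independent of Sections~\ref{sec:thick}--\ref{sec:proof}. Section~\ref{sec:formulae} gives the constants in examples.

\section{Gromov-Witten invariants}\label{sec:GW}

Let $H=H^{\rm ev}(X,\bc)$, with Poincar\'e pairing $(\ ,\ )$ and small quantum product $\star$. All Novikov variables are set to $1$. The operator $\mu$ acts on $H^{2p}$ by $p-N/2$ and is skew for the pairing. Let $\Omega^g_n:H^{\otimes n}\to H^*(\mb_{g,n})$ be the Gromov-Witten classes and let $\Theta^g_n$ be their degree zero part. Let $\Theta^0_2$ be the pairing.

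Define $S(t)\in\operatorname{End}(H)[[t]]$ by
\[
(S(t)\gamma,\phi)=(\gamma,\phi)+\sum_{b\geq0}\langle\tau_b(\gamma)\tau_0(\phi)\rangle^0\,t^{b+1}.
\]
The comparison of descendants with ancestors \cite{KM} states that
\begin{equation}\label{eq:KM}
\sum_{\mathbf b}\Big\langle\prod_i\tau_{b_i}(\gamma_i)\Big\rangle^g\prod_it_i^{b_i}
=\int_{\mb_{g,n}}\frac{\Omega^g_n(S(t_1)\gamma_1,\dots,S(t_n)\gamma_n)}{\prod_i(1-t_i\psi_i)}.
\end{equation}
It remains true when a class from $\mb_{g,n}$ is inserted on both sides. The divisor equation and the genus zero topological recursion relation give
\begin{equation}\label{eq:ODE}
t\,S'(t)=(\mu+t\,c_1\star)S(t)-S(t)(\mu+t\,c_1\cup).
\end{equation}
Hence $S$ is entire and $\|S(t)\|\leq Ce^{C|t|}$. Put
\[
\xi(t)=S(t)\,\pt,\qquad G(t)=(\xi(t),1)=\sum_{d\geq0}G_dt^d .
\]
The series $G$ is the quantum period of $X$. Our main estimate is the following.

\begin{proposition}\label{th:key}
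The coefficients $G_d$ are non-negative. Moreover:
\begin{enumerate}
\item[(i)] If $\alpha$ is the class of an algebraic cycle, then $|(\xi(t),\alpha)|\leq C\,G(|t|)$ for complex $|t|\geq1$.
\item[(ii)] If $n\geq1$ and $(g,n)\neq(0,1)$, then $\Theta^g_n(\xi(t),\dots,\xi(t))\geq C^{-1}G(t)^n$ for large real $t$.
\end{enumerate}
\end{proposition}

Throughout, $C$ denotes a positive constant independent of $t$ and of the degree. The degree of a curve is its anticanonical degree.

\section{Thickened maps}\label{sec:thick}

Embed $X$ in projective space by $-mK_X$ and fix a very general point $x\in X$. Choose homogeneous coordinates $s_j$ so that the $s_j/s_0$, $j\geq1$, vanish at $x$ and the first $N$ of them are local coordinates $u$ on $X$. We use two facts from \cite[II.3, IV.3, V.2]{Kol}.
\begin{itemize}
\item If $f:\bp^1\to X$ passes through $x$, then $f^*T_X$ is nef. In particular, $x$ lies outside the closed set swept out by rational curves of degree one.
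\item Since $X$ is rationally connected, any finite collection of jets at distinct points of $\bp^1$ is attained by a map $f:\bp^1\to X$ for which the summands of $f^*T_X$ have degrees as large as we wish. We call this \emph{interpolation}.
\end{itemize}

\subsection{Two moduli spaces}
We treat two kinds of domain together, one for each part of Proposition~\ref{th:key}.

(I) Let $\mathcal C=\bp^1$ with coordinate $w_1$, and put $n=1$, $p_1=\infty$ and $\eta=0$. The \emph{core} is the point $0$ and the \emph{cap} is $\mathcal C$ itself. Fix a smooth projective variety $\Lambda$ with a map to $X$. Let $\alpha$ be its class and $c$ the codimension of $\alpha$.

(II) Fix a smooth pointed curve $(\Sigma,q_1,\dots,q_n)$ of genus $g$, with local coordinates $z_i$ at $q_i$. Let $\eta$ be the coordinate on $\mathbb A^1$ and let $\mathcal C\to\mathbb A^1$ be the blow-up of $\Sigma\times\mathbb A^1$ at the points $(q_i,0)$. Let $p_i$ be the strict transform of $q_i\times\mathbb A^1$. The fibre over $\eta=0$ consists of the \emph{core} $\Sigma$ and $n$ rational \emph{caps} with coordinates $w_i=\eta/z_i$. Each cap meets the core at $w_i=0$ and $p_i$ at $w_i=\infty$. Put $c=N(g+n-1)$.

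Let $M_d$ be the stack of stable maps $(\pi,f):C'\to\mathcal C_\eta\times X$ with the following properties. The curve $C'$ has the genus of $\mathcal C_\eta$, the map $\pi$ has degree one and is an isomorphism near each $p_i$, the map $f$ has degree $d$, and $f(p_i)=x$. In case (I) we also include a marked point $q$ over $0$ and a lift of $f(q)$ to $\Lambda$.

The stack of domains $\pi$ is pure dimensional, and $R\Gamma(f^*T_X(-\sum p_i))$ gives a perfect obstruction theory relative to it. In case (I) we take the fibre product with $\Lambda$. This replaces the obstruction space $H^1(\mathcal F)$ by the cokernel of $T_\Lambda\to H^1(\mathcal F(-q))$, and we leave this replacement implicit from now on. The virtual dimension is $d-c$ in case (I) and $d-c+1$ in case (II).

The torus $\bc^*$ acts so that $w_i$ and $\eta$ have weight one. Write $\vol$ for the equivariant integral of $1$, defined by localisation, with the equivariant parameter set to $1$. Thus a line whose coordinate has weight $a$ has volume $1/a$.

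A fixed map has $\eta=0$, is constant on the caps, and has all its other components over the core. Smoothing the node on the $i$th cap contributes $1/(1-\psi_i)$. The remaining normal directions and equations have weight one and are topologically trivial. In case (II) they are $\eta$ and the $n$ equations which express $\eta$ as a product of smoothing parameters. Virtual localisation \cite{GP}, and (\ref{eq:KM}) with the class of a point inserted, give
\begin{equation}\label{eq:loc}
\sum_d\vol[M_d]^{\rm vir}\,t^{d-c}=
\begin{cases}(\xi(t),\alpha)&\text{in case (I)},\\ \Theta^g_n(\xi(t),\dots,\xi(t))&\text{in case (II)}.\end{cases}
\end{equation}
For $(g,n)=(0,2)$ one applies (\ref{eq:KM}) with a third point carrying the class $1$.

The \emph{special fibres} of a map are the preimage of the core, when $\eta=0$, and the positive dimensional fibres of $\pi$ over other points. We call the latter \emph{side fibres}. The \emph{defect} is the total degree of $f$ on the special fibres.

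Remove the $p_i$ from $\mathcal C$ and contract the core, to obtain a family of affine curves. Choose a basis of hyperplanes missing $x$. Recording $\eta$ and the push-forwards to the affine curve of the divisors cut by these hyperplanes gives an equivariant morphism $\varpi$ from $M_d$ to an affine space with positive weights. It is proper, since a bubble can form at $p_i$ only if one of these divisors approaches $p_i$. It retains $f$ away from the special fibres, and only the position and degree of each side fibre.

A cap of degree $a$ moves in a smooth family of dimension $a$. A side fibre of degree $a$ lowers the dimension of the family of caps by $a$ and adds one parameter, its position. If $a=1$ there are only finitely many positions, because the cap must meet a curve of degree one there. Hence:
\begin{equation}\label{eq:count}
\text{a side fibre of degree $a$ lowers the dimension of the image under $\varpi$ by at least }\max(a-1,1).
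\end{equation}
In particular, maps with $\eta=0$ and defect $\delta$ have image of dimension at most $d-\delta/2$. Take $\Lambda=X$ in (\ref{eq:loc}). It follows that $G_d$ is the volume of the closure of the family of caps of degree $d$, so $G_d\geq0$.

\subsection{Nilpotent poles}
Fix a large integer $K$. Introduce vectors $\nu_{ij}$ with $N$ components, of weight $-j$, for $1\leq i\leq n$ and $0\leq j\leq K$. Let $R=nN(K+1)$ be the number of these variables. Over a ring in which they are nilpotent, replace the condition $f(p_i)=x$ by the following one. The map $f$ is defined away from $p_i$, reduces modulo $\nu$ to a map sending $p_i$ to $x$, and satisfies
\[
u\circ f=\sum_{j=0}^K\nu_{ij}w_i^j+O(1/w_i).
\]
The other coordinates of $f$ near $p_i$ are power series in $u$, so this local condition is unobstructed.

Modulo any power of $\nu$ the poles have bounded order, and we get a nilpotent thickening of $M_d$. The limit $M_d^+$ is a formal stack. By means of $(\varpi,\nu)$, which we again call $\varpi$, it is proper over the formal spectrum of an excellent regular ring. By Grothendieck's existence theorem its coarse space comes from a projective scheme over that ring. We use the intersection theory of \cite[Chapter 20]{Ful} there, with rational coefficients.

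With $\nu$ free to vary, the obstruction sheaf of $M_d^+$ has fibres
\[
\Ob=H^1\big(C',f^*T_X(K\textstyle\sum p_i)\big),
\]
where $f^*T_X$ is extended over $p_i$ by the frame $\partial/\partial u$. The virtual class is the intersection with the zero section of a cone in a vector bundle $E$ that surjects onto $\Ob$. The cone is the preimage of a cycle in $\Ob$ \cite{BF,CL}. The Gysin pull-back of $[M_d^+]^{\rm vir}$ to $\nu=0$ is $[M_d]^{\rm vir}$.

For an invariant cycle on $M_d^+$ or on $E$, define $\vol$ by first applying the Gysin maps for $\nu=0$ and for the zero section. \emph{All dimensions will be counted after these Gysin maps}, so we subtract $R$, and on $E$ also its rank. We use two rules.
\begin{enumerate}
\item[(V1)] If $h$ is a homogeneous rational function on $V$, then $\vol(\dv h)=\wt(h)\vol(V)$.
\item[(V2)] Volume is preserved by proper push-forward. It vanishes on a cycle whose support has image under $\varpi$ of smaller dimension than the cycle.
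\end{enumerate}
Given $e$, call a variety \emph{negligible} if all its points with $\nu=\eta=0$ have defect greater than $e$. Its image has dimension less than $d-e/2+1$. The cycles we consider have dimension at least $d-C$, and we take $e$ so large that negligible components have volume zero.

We also need quasimaps. For $\dd=(d_1,\dots,d_n)$ let $Z^+_\dd$ parametrise, on each cap, a tuple of polynomials $s(w_i)$ that satisfies the equations of $X$ and the above condition at $w_i=\infty$, with $s_0$ monic of degree $md_i$. It is affine. Its coordinates are $\nu$ and the coefficients of $s_0$ and of $s_j\bmod s_0$, and these coefficients have positive weights. Multiplication by $w_i^{me_i}$ embeds $Z^+_{\dd-\ee}$ in $Z^+_\dd$.

Let $J_k$ be the variety of $k$-jets of curves in $X$. For an invariant irreducible subvariety $Y\subset J_k^n$, let $[Y]_\dd\subset Z^+_\dd$ be the closure of the locus where the tuples have no base points and their jets at $w_i=0$ lie in $Y$. A \emph{jet polynomial} is a homogeneous polynomial in the jets in an affine chart $s_{j}\neq0$ on each cap, multiplied by powers of the $s_j(0)$ that clear its denominators. It is a function on $Z_\dd^+$ of weight at most $C|\dd|$.

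\subsection{Local models}
The \emph{$k$-type} of a map consists of its restriction to the special fibres, the positions of the side fibres, and the $k$-jets of the rest of the map where it meets the special fibres. In case (I) it includes the point of $\Lambda$. It is made up of a core type and a collection of side types. The $k$-types of defect at most $e$ form a stack of finite type.

Consider a point with $\nu=\eta=0$. Call its formal neighbourhood in $M_d^+$ \emph{$l$-free} if on each cap $H^1(f^*T_X(Kp_i-\Xi))=0$ for divisors $\Xi$ of degree $l$. Make the same definition in $M_d$, with $-p_i$ in place of $Kp_i$. Since $f^*T_X$ is nef on caps, \emph{every} such neighbourhood in $M_d^+$ is $l$-free when $K\geq l$. This is the purpose of the thickening.

\begin{lemma}\label{th:model}
Given $e$ and $k$, the following holds for large $l$. Let $A_1$ and $A_2$ be $l$-free neighbourhoods, of any degrees, of points that have the same $l$-type and defect at most $e$.
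\begin{enumerate}
\item[(a)] There are a noetherian complete local scheme $A$ and formally smooth maps $A\to A_1$, $A\to A_2$ such that the two families over $A$ have the same domain, the same $k$-type at each point, and the same obstruction sheaf and cone.
\item[(b)] At each point of $A_1$, the space $\Ob$ is the sum of local obstruction spaces of the special fibres, each determined by its $l$-type. Up to smooth factors, $A_1$ with its cone is a product of one factor for each special fibre.
\end{enumerate}
The assertions that do not involve obstructions hold also for $Z^+_\dd$, with the origins and base points in place of the special fibres.
\end{lemma}

\begin{proof}
Let $\mathcal D$ be the functor of deformations of $(\pi,f)$ restricted to the formal neighbourhood of the special fibres. It is a product over these fibres, and the side factors do not depend on $\eta$. We first construct automorphisms of $\mathcal D$.

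Choose a general hyperplane $H_0$. For any deformation, $D=f^*H_0$ is a finite flat divisor in the formal neighbourhood, of degree at most $me$. Near each special fibre choose a function $\phi$ on $\mathcal C$ that vanishes on the fibre but not identically on any cap. A local coordinate will do, except at the core in case (II). There we take $\eta^a$ times a function on $\Sigma$ with poles of order exactly $a$ at the $q_i$ and no other poles. Put
\[
\chi=\phi\prod_{y\in D}(\phi-\phi(y)).
\]
This function vanishes on $D$ and on every special fibre of the deformed map. Its order on the caps of the original map is bounded in terms of $e$.

Choose polynomial vector fields $\theta_j$, of degree at most $a$ say, that generate the tangent bundle of the affine variety $X\setminus H_0$. The bound $a$ can be taken independent of $H_0$. For formal functions $h=(h_j)$ on $\mathcal C$, let $\Phi_h$ be the time one flow of
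\[
\chi^{k+a}\sum_jh_j\theta_j .
\]
The affine coordinates of $f$ have simple poles along $D$. So for $r\geq1$ the $r$th term of the exponential series is regular and divisible by $\chi^{rk}$. Hence $\Phi_h$ is an automorphism of $\mathcal D$. It preserves the domain and $D$, and it is the identity modulo $\chi^k$. After increasing $k$, it preserves the required types at all nearby points.

Functions $h_j$ can be prescribed arbitrarily on the formal caps beyond a bounded order. At the core in case (II) this follows from Riemann-Roch. Consequently these vector fields give, on the original caps, all sections of $f^*T_X$ that vanish to some fixed order. By successive approximation, two germs with the same $l$-type differ by some $\Phi_h$ when $l$ is large. We use this to identify the functors $\mathcal D$ of $A_1$ and $A_2$.

We claim that $(h,f)\mapsto\Phi_hf$, for $h$ infinitesimal and $f$ in $A_i$, is a formally smooth map to $\mathcal D$. Suppose that $\Phi_hf$ has been lifted over a small extension. Lift $h$ arbitrarily. This determines a lift of the domain, and a lift of $f$ near the special fibres. The map $f$ also lifts near the $p_i$, and on the rest of the caps, which is affine. These lifts differ by sections of $f^*T_X$ on punctured discs. Changing the lift of $h$ alters them by arbitrary sections that vanish to the fixed order. The obstruction to gluing therefore lies in $H^1(f^*T_X(Kp_i-\Xi))$ on the caps, or its analogue for $M_d$, with $\Xi$ of bounded degree. This group is zero, which proves the claim.

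The fibre product over $\mathcal D$ of the two maps is formally smooth over $A_1$ and $A_2$. It is $A_1$ times a formal affine space. As in the proof of uniqueness of hulls, keep finitely many coordinates of this affine space, enough for the tangent map to $A_2$ to be surjective. This gives $A$. The same argument applies to a product of neighbourhoods, one for each factor of $\mathcal D$, and gives the product decomposition.

The linear version of the gluing argument shows that $\Ob$ maps isomorphically to the sum of the groups $H^1(f^*T_X)$ on the formal neighbourhoods. These groups are quotients of sums of copies of $H^1(\mathcal O(-aD))$, for a fixed large $a$. So they are killed by a bounded power of $\chi$, and we may assume that $\chi^k$ kills them. They can then be computed modulo $\chi^k$, and they vanish where there is no special fibre. This identifies the two obstruction sheaves on $A$.

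The obstruction to a lifting is the \v Cech class of the differences of local lifts, which can be chosen with a common divisor $D$. Applying $\Phi_h$ does not change this class modulo $\chi^k$. The cycle that the cone defines in $\Ob$ depends only on $\Ob$ and on these classes \cite[\S2]{CL}. So the cones agree, and the cone of a product is the product of the cones \cite{BF}.

For quasimaps, let $D$ be the zero divisor of a general linear combination of the $s_j$. The flows and the gluing argument are unchanged.
\end{proof}

By interpolation, every type occurs at an $l$-free point of some $M_d$. Near such a point, the maps with special fibres of given degrees are smooth over the stack of types. Hence finitely many $d$ suffice to realise all types of defect at most $e$. We call these algebraic families \emph{reference families}, and we choose them for quasimaps in the same way. Lemma~\ref{th:model} transfers dimension counts from them to the thickened spaces. For example, $[Y]_\dd$ has dimension $|\dd|-\operatorname{codim}Y$.

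Let $B$ be an invariant irreducible locally closed set of core types on which the core obstruction space is a vector bundle $\Ob_B$. Let $W\subset\Ob_B$ be an invariant irreducible subvariety dominating $B$. Let $\sigma$ be a finite list of components of the cones of side factors, each having one side fibre at its generic point. Write $[W;\sigma]\subset E$ for the closure of the locus with $\eta=0$ whose core data lie in $W$ and whose side data lie in $\sigma$.

Let $M_d^{\rm main}\subset M_d^+$ be the closure of the locus of maps with smooth domain.

\begin{lemma}\label{th:univ}
Up to negligible components, the following cycles have finite expansions whose terms and coefficients are independent of the degree and of $K\gg0$.
\begin{enumerate}
\item[(a)] The part of the cone contained in $\eta=0$ is a combination of cycles $[W;\sigma]$.
\item[(b)] So is the divisor on $[W;\sigma]$ of a homogeneous rational function on $W$.
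\item[(c)] In case (II), the divisor of $\eta$ on $E|_{M_d^{\rm main}}$ is a positive combination of cycles $[\Ob_B;\emptyset]$.
\item[(d)] The divisor on $[Y]_\dd$ of a jet polynomial that is non-zero on $Y$ is a positive combination of cycles $[Y']_{\dd-\ee}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Each cycle is defined in terms of the cone and of $k$-types, for some $k$. By Lemma~\ref{th:model}(a), its germs at two points of the reference families with the same $l$-type correspond. Stratify by the degrees of the special fibres. The components with generic point in a given stratum, and their multiplicities, are therefore pulled back from a cycle over the stack of $l$-types. This gives a finite expansion. A second application of Lemma~\ref{th:model}(a), with $l$ in place of $k$, carries the expansion to every point of defect at most $e$ in every thickened space.

It remains to check the form of the terms. In (a) it follows from Lemma~\ref{th:model}(b). In (b), near the generic point of a component of the divisor, $[W;\sigma]$ is a sum of products of a cycle in the core factor with components of the side cones. The function comes from the core factor. So the component is again such a product, and it is generic in the side factors. In (c) and (d) the same argument applies, and there the generic points of the side factors have no side fibres or base points.
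\end{proof}

Only finitely many of these expansions will be used for a given $\Lambda$ or $(g,n)$. We choose $K$ after all of them.

\section{Volumes}\label{sec:vol}

The variables $\nu$ have non-positive weights, so effective cycles need not have positive volume. The next proposition shows that the cycles $[Y]$ have positive volume asymptotically. Put
\[
G_Y(t)=\sum_\dd\vol[Y]_\dd\;t^{|\dd|-\operatorname{codim}Y}.
\]

\begin{proposition}\label{th:vol}
Let $Y\subset J_k^n$ be an invariant irreducible subvariety and let $K$ be large. Then $|G_Y(t)|\leq C\,G(|t|)^n$ for $|t|\geq1$, and $G_Y(t)\geq C^{-1}G(t)^n$ for large real $t$.
\end{proposition}

\begin{proof}
Deform $[Y]_\dd$ to its normal cone along $\nu=0$, by putting $\nu=\epsilon\nu'$. Give $\epsilon$ weight $-\lambda$, so that $\nu'_{ij}$ has weight $\lambda-j$. Let $v_{Y,\dd}(\lambda)$ be the volume of the normal cone multiplied by the product of the weights of the $\nu'$. It is a polynomial in $\lambda$ of degree at most $R$, as one sees by degenerating to coordinate subspaces. By the definition of the Gysin map,
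\[
v_{Y,\dd}(0)=\vol[Y]_\dd .
\]
For $\lambda>K$ all the weights on the cone are positive, so each of its components contributes positively. If $Y=J_k^n$, then $\nu=0$ cuts out the closure of the family of caps, with multiplicity one, together with pieces of smaller dimension by (\ref{eq:count}). In this case $v_{Y,\dd}$ is the constant $G_\dd=\prod G_{d_i}$.

\emph{Step 1: orders of vanishing.} Let $h$ be a jet polynomial that is non-zero on $Y$. Let $V$ be a component of $[Y]_\dd$, and let $F$ be a component of $\epsilon=0$ in the normalised deformation space of $V$. We claim that
\begin{equation}\label{eq:ord}
\ord_Fh\leq C\ord_F\epsilon .
\end{equation}
The image of $F$ in $\{\nu=0\}$ has ordinary dimension at least $|\dd|-\operatorname{codim}Y$. By (\ref{eq:count}) it contains a point of bounded defect. By Lemma~\ref{th:model}, the germ of $([Y]_\dd,\dv h)$ at that point is, up to smooth maps, a germ in one of finitely many reference families. Pull back a fixed log resolution. This gives a resolution of the germ of $V$ on which $h$ is locally a unit times $\prod y_a^{m_a}$, where the $y_a$ are coordinates and $m_a\leq C$.

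Among the coordinates of the deformation space other than $\epsilon$, choose a maximal set $\phi_1,\phi_2,\dots$ that is algebraically independent on $F$. The top degree form $d\log\epsilon\wedge d\phi_1\wedge d\phi_2\wedge\cdots$ has exactly a simple pole along $F$. It equals $\epsilon^{-r}d\log\epsilon\wedge\omega$, where $r\leq R$ is the number of the $\nu'$ chosen and $\omega$ is a regular form of top degree on the resolution. Now $\omega$ is $\prod y_a$ times a logarithmic form, and logarithmic forms have at most simple poles along any divisor. Hence $\sum\ord_Fy_a\leq R\ord_F\epsilon$, which proves (\ref{eq:ord}).

\emph{Step 2: a B\'ezout inequality.} On the deformation space, the divisor of $h$ is the strict transform of its divisor on $V$ plus $\sum(\ord_Fh)F$. Intersect with $\epsilon=0$ and use (V1). The normal cone of the divisor of $h$ on $V$ then has volume
\[
\sum_F\big(\wt(h)\ord_F\epsilon+\lambda\ord_Fh\big)\vol(F),
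\]
whereas the normal cone of $V$ has volume $\sum(\ord_F\epsilon)\vol(F)$. Put $r=|\dd|+1$. By (\ref{eq:ord}) and positivity, every term $[Y']_{\dd-\ee}$ in Lemma~\ref{th:univ}(d) satisfies
\begin{equation}\label{eq:bez}
0\leq v_{Y',\dd-\ee}(\lambda)\leq C\,r\,v_{Y,\dd}(\lambda)\qquad\text{for }K+1\leq\lambda\leq K+1+r .
\end{equation}

\emph{Step 3: the upper bound.} Let $a=\operatorname{codim}Y$. We may assume $a\geq1$. The variety $Y$ is reached from $J_k^n$ by taking a component of the divisor of a jet polynomial $a$ times. So $0\leq v_{Y,\dd}\leq Cr^aG_\dd$ on the interval in (\ref{eq:bez}). This interval has length $r$ and the polynomial has degree at most $R$. Rescaling the interval shows that the derivative is at most $Cr^{a-1}G_\dd$ in absolute value on $[0,K+1]$. Hence
\begin{equation}\label{eq:up}
|\vol[Y]_\dd|\leq Cr^aG_\dd,\qquad \vol[Y]_\dd\geq v_{Y,\dd}(K+1)-Cr^{a-1}G_\dd .
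\end{equation}

\emph{Step 4: the lower bound.} Fix a point of $Y$ and a family of caps on which $f^*T_X$ is very positive. By interpolation, attach at the origin of the $i$th cap a very positive rational curve, of some degree $e_i$, that has the $i$th chosen jet at another point. Smooth all the nodes with the same parameter, keeping these jets fixed. Since $Y$ is invariant, the smoothed caps lie in $[Y]$. Thus a component of $[J_k^n]_{\dd-\ee}$ is contained in $[Y]_\dd$ in a reference family.

Suppose that this component lies in some $[Y']_{\dd-\ee'}$ with $e_i'<e_i$. It then lies in the divisor of a coordinate $s_j(0)$ of the $i$th cap that is non-zero on $Y'$. So $[J^n_k]_{\dd-\ee}$ is reached from $[Y]_\dd$ by $|\ee|-a$ applications of Lemma~\ref{th:univ}(d). These expansions are independent of $\dd$, so (\ref{eq:bez}) gives, for all $\dd\geq\ee$,
\begin{equation}\label{eq:low}
v_{Y,\dd}(K+1)\geq C^{-1}r^{a-|\ee|}G_{\dd-\ee}.
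\end{equation}

\emph{Step 5: summation.} For $t\geq1$ give $\dd$ probability $G_\dd t^{|\dd|}/G(t)^n$. Then $\mathbb E\,2^{|\dd|}\leq G(2t)^n\leq e^{Ct}$, so $\mathbb E\,r^j\leq C_jt^j$ for every $j\geq0$. The first inequality in (\ref{eq:up}) now gives the upper bound for $G_Y$. The second, with (\ref{eq:low}) and a shift of $\dd$, gives
\[
\frac{G_Y(t)}{G(t)^n}\geq C^{-1}\,\mathbb E\Big(\frac t{r+|\ee|}\Big)^{|\ee|-a}-\frac Ct .
\]
The expectation is bounded below by Jensen's inequality.
\end{proof}

For a cycle $[W;\sigma]$ of dimension $d-a$, put $G_{W;\sigma}(t)=\sum_d\vol[W;\sigma]\,t^{d-a}$.

\begin{lemma}\label{th:reduce}
Each $G_{W;\sigma}$ is a finite linear combination of series $t^{-j}G_Y$ with $j\geq0$. The series $G_{\Ob_B;\emptyset}$ is a non-negative multiple of $G_Y$, where $Y$ is the closure of the image of $B$ in $J_k^n$.
\end{lemma}

\begin{proof}
First let $W=\Ob_B$. If $\sigma$ is empty, the cycle is the restriction of $E$ to its support. The support pushes forward to the cycles $[Y]_\dd$ multiplied by the degree of $B\to Y$, which is zero if this map has positive dimensional fibres. If $\sigma$ is not empty, the cycle has the same dimension as before, because cones are pure dimensional. By (\ref{eq:count}) the image of its support has smaller dimension, so its volume is zero by (V2).

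For general $W$ we use induction on the dimension of the support in $M_d^+$, minus $d$. When this is small enough the volume vanishes by (V2). The equivariant Chow group of $\Ob_B$ is generated over $\bq[z]$ by invariant subvarieties $W'$, with relations $\dv h=\wt(h)\,z\,[W']$ for homogeneous rational functions $h$ on $W'$ \cite[Theorem 2.1]{Bri}. It is also isomorphic to that of $B$ by pull-back. After shrinking $B$ we therefore have an identity
\[
[W]=a_0z^{j_0}[\Ob_B]+\sum_{i\geq1}a_iz^{j_i}\big(\dv h_i-\wt(h_i)\,z\,[W_i]\big),
\]
with rational $a_i$ and $j_i\geq0$. Replace each $z^j[W']$ by $t^{-j}G_{W';\sigma}$. By (V1), each bracket becomes minus the series of those components of the divisor of $h_i$ on $[W_i;\sigma]$ that have smaller support. By Lemma~\ref{th:univ}(b) these form a finite combination of cycles $[W';\sigma']$, independent of $d$, and the induction applies. No cycle in this process has smaller dimension than $[W;\sigma]$, so negligible components never contribute.
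\end{proof}

\section{Proof of Theorem \ref{th:main}}\label{sec:proof}

\subsection{The main estimate}

\begin{proof}[Proof of Proposition~\ref{th:key}]
We saw in Section~\ref{sec:thick} that $G_d\geq0$. For (i) we may assume, by resolution of singularities, that $\alpha$ is the class of a smooth $\Lambda\to X$. By (\ref{eq:loc}) and Lemmas~\ref{th:univ}(a) and~\ref{th:reduce}, the series $(\xi(t),\alpha)$ is a finite combination of series $t^{-j}G_Y$ with $j\geq0$. Proposition~\ref{th:vol} gives (i).

For (ii), divide the non-negligible components of the cone in case (II) into three groups. They all have dimension $d-c+1$.

\emph{Components contained in $\eta=0$.} In (\ref{eq:loc}) the exponent of $t$ is one less than their dimension. By Lemmas~\ref{th:univ}(a) and~\ref{th:reduce}, they contribute a finite combination of series $t^{-j}G_Y$ with $j\geq1$. This is $O(G(t)^n/t)$.

\emph{Components with $\eta\neq0$ and a side fibre at the generic point.} By Lemma~\ref{th:model}(b) all obstructions come from the side fibres, so the restriction of the map to $\Sigma$ is unobstructed. It moves in a family of the expected dimension, and the count (\ref{eq:count}) applies. These components have volume zero by (V2).

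\emph{Components with smooth domain at the generic point.} Here $\Ob=0$ by Lemma~\ref{th:model}(b), so these components make up $E|_{M_d^{\rm main}}$. Since $\eta$ has weight one, their volume equals that of the divisor of $\eta$. By Lemmas~\ref{th:univ}(c) and~\ref{th:reduce}, they contribute $\sum m_YG_Y$ with all $m_Y\geq0$.

The $m_Y$ are independent of $d$, so we can test them at $d=0$. There a thickened map with $\eta\neq0$ is an $N$-tuple of nilpotent sections of $\mathcal O_\Sigma(K\sum q_i)$. For large $K$ these maps are unobstructed, and their closure is the completion of a vector bundle over $\mathbb A^1$. Its fibre at $\eta=0$ is embedded by $\nu$, so it has non-zero push-forward to $Z^+_{\mathbf 0}$. Hence some $m_Y$ is positive. By Proposition~\ref{th:vol} the third group contributes at least $C^{-1}G(t)^n$, which proves (ii).
\end{proof}

\subsection{Asymptotics}
We use a theorem of Chen \cite{Che}: the quantum connection of a Fano manifold has unramified exponential type and quasi-unipotent regularised monodromy. This means that the formal solutions at $t=\infty$ of
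\begin{equation}\label{eq:y}
t\,y'=(\mu+t\,c_1\star)\,y
\end{equation}
are spanned by series $e^{ut}\sum t^{a}(\log t)^jv_{a,j}$. Here $u$ is an eigenvalue of $c_1\star$, the exponents $a$ are rational, with bounded denominators and bounded above, and $j$ is bounded.

\begin{proof}[Proof of Theorem~\ref{th:main}]
Let $\overline H$ be the span of the algebraic classes modulo numerical equivalence. The pairing on $\overline H$ is non-degenerate, and $\mu$ and $c_1\star$ act on it. Virtual classes are algebraic. So the coefficients of $\xi$ are algebraic, and the right side of (\ref{eq:KM}) for $\gamma_i=\pt$ depends only on the image of $\xi$ in $\overline H$. We work in $\overline H$. Proposition~\ref{th:key}(i) says that
\begin{equation}\label{eq:norm}
\|\xi(t)\|\leq C\,G(|t|)\qquad\text{for }|t|\geq1 .
\end{equation}

By (\ref{eq:ODE}), the function $y=t^{N/2}\xi$ solves (\ref{eq:y}). In a small sector around the positive axis, expand $y$ in a basis of solutions asymptotic to formal ones. Let $T$ be the largest real part of an eigenvalue $u$ that occurs. Then $G(t)\leq t^Ce^{Tt}$ for large $t$. If a non-real $u$ with real part $T$ occurred, then on a nearby ray $\|y\|$ would grow exponentially faster than $e^{T|t|}$, contrary to (\ref{eq:norm}). Hence $T$ is an eigenvalue, and
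\[
y(t)=e^{Tt}t^a(\log t)^j\,(v+o(1))\qquad\text{as }t\to+\infty
\]
for some $v\neq0$. Proposition~\ref{th:key}(ii) and (\ref{eq:norm}) give
\[
(v,v)>0,\qquad C^g_n:=\Theta^g_n(v,\dots,v)>0 .
\]

Let $\hat y$ be the formal solution with exponent $T$ that occurs in $y$. Since $\mu$ is skew and $c_1\star$ is symmetric, the formal series $(\hat y(t),\hat y(e^{\pi i}t))$ is constant. Its leading term is $e^{\pi ia}t^{2a}(\log t)^{2j}(v,v)$. Therefore $a=j=0$, and
\[
\xi(t)=t^{-N/2}e^{Tt}(v+o(1)).
\]
Since $G(t)\geq1$, we have $T>0$.

Substitute this into (\ref{eq:KM}). The degree zero part of $\Omega^g_n$ contributes $\Theta^g_n(\xi(t_1),\dots,\xi(t_n))\,P^g_n(t_1,\dots,t_n)$. The other parts contribute $O\big((\sum t_i)^{3g-4+n}\prod\|\xi(t_i)\|\big)$. The coefficients of $P^g_n$ are non-negative and that of each $t_i^{3g-3+n}$ is positive. So the first contribution dominates, and the theorem follows.
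\end{proof}

\section{The Gamma class}\label{sec:gamma}

Property $\mathcal O$ says that the spectral radius $T$ of $c_1\star$ on $H$ is a simple eigenvalue, and that the eigenvalues of modulus $T$ are the $\zeta T$ with $\zeta^\rho=1$. Given Gamma conjecture I, the limit
\begin{equation}\label{eq:GI}
v_0=\lim_{t\to+\infty}(2\pi)^{-N/2}e^{Tt}\,S(-t)\,t^\mu t^{-c_1}\widehat\Gamma_X
\end{equation}
exists, is an eigenvector for $T$, and satisfies $(v_0,v_0)=1$ \cite[Proposition 3.4.8]{GGI}. It spans a field factor of the full quantum cohomology. Indeed, a product of two odd classes in this factor is a nilpotent multiple of $v_0$ and hence zero, so the factor has no odd part. Putting $\kappa=(v_0,1)$ we get $\Theta^g_n(v_0,\dots,v_0)=\kappa^{2-2g-n}$.

\begin{proof}[Proof of Theorem~\ref{th:gamma}]
Write $S(t)t^\mu=\sum_sW_st^s$, where $s+N/2$ is an integer. For large $s$ put
\[
Y_s=W_s\,\Gamma(1+s+c_1)\,T^{-s-c_1}.
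\]
Equation (\ref{eq:ODE}) reads $(s-\mu)W_s+W_sc_1=c_1\star W_{s-1}$. With $U=T^{-1}c_1\star$, it becomes
\[
Y_s=\big(1+\mu/s+O(s^{-2})\big)\,UY_{s-1},
\]
where the error term is a linear operator on $\operatorname{End}(H)$.

For $\zeta^\rho=1$, multiplication by $\zeta^p$ on $H^{2p}$ is an automorphism of $\star$. It takes $v_0$ to an eigenvector $v_\zeta$ of $U$ with simple eigenvalue $\zeta^{-1}$. So $H$ is the orthogonal sum of the lines $\bc v_\zeta$ and a subspace $H'$ on which $U$ has spectral radius less than one.

A substitution $Y_s=(1+A/s)Y'_s$ removes the off-diagonal blocks of the term of order $1/s$. The diagonal blocks of $\mu$ on the lines vanish, because $\mu$ is skew. It follows that $Y'_s$ is bounded, that its $H'$ component is $O(s^{-2})$, and that its $v_\zeta$ component, multiplied by $\zeta^{s+N/2}$, converges with error $O(1/s)$. By the dimension constraint, $Y_s$ takes values in the sum of the $H^{2p}$ with $p\equiv s+N/2\bmod\rho$. This makes the limits equal, so
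\begin{equation}\label{eq:Y}
Y_s=\sum_\zeta\zeta^{-s-N/2}\,v_\zeta\otimes\ell+O(1/s)
\end{equation}
for a linear form $\ell$ on $H$.

To find $\ell$, note that up to finitely many terms
\[
S(t)t^\mu t^{c_1}=\sum_sY_s\frac{(Tt)^{s+c_1}}{\Gamma(1+s+c_1)}.
\]
By (\ref{eq:Y}), $e^{-Tt}S(t)t^\mu t^{c_1}\gamma\to\ell(\gamma)v_0$. The pairing of $S(t)t^\mu t^{c_1}\gamma$ with $S(-t)t^\mu t^{-c_1}\widehat\Gamma_X$ is the constant $(\gamma,\widehat\Gamma_X)$. Hence (\ref{eq:GI}) gives $\ell(\gamma)=(2\pi)^{-N/2}\int_X\gamma\,\widehat\Gamma_X$.

Let $L_i(s)=\ell\big(\gamma_i\,T^{s+c_1}/\Gamma(1+s+c_1)\big)$. By the hypothesis on $\gamma_i$, it is asymptotic to a non-zero constant times $(\log s)^{N-p_i}T^s/\Gamma(1+s)$. So for fixed $\beta$,
\[
W_{s_i-\beta}\gamma_i=(b_i/T)^\beta L_i(s_i)\Big(\sum_\zeta\zeta^{\beta-b_i-p_i}v_\zeta+o(1)\Big).
\]
By (\ref{eq:KM}), the invariant is $\sum_\beta\int\Omega^g_n(W_{s_1-\beta_1}\gamma_1,\dots,W_{s_n-\beta_n}\gamma_n)\prod\psi_i^{\beta_i}$. The terms with $|\beta|=3g-3+n$ involve only $\Theta^g_n$. This form vanishes on vectors from different field factors, and by homogeneity
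\[
\Theta^g_n(v_\zeta,\dots,v_\zeta)=\zeta^{N(1-g)}\kappa^{2-2g-n}.
\]
Under the congruence in the theorem the $\rho$ values of $\zeta$ contribute equally, and together they give the stated expression. The terms with smaller $|\beta|$ are smaller by a factor $O(1/\sum b_i)$.
\end{proof}

\section{Formulae}\label{sec:formulae}

Under the hypothesis of Theorem~\ref{th:gamma}, its proof gives $\xi(t)\sim(2\pi t)^{-N/2}e^{Tt}v_0$. So the number $T$ is the same in both theorems, and
\[
G(t)\sim\kappa\,(2\pi t)^{-N/2}e^{Tt},\qquad C^g_n=(2\pi)^{-nN/2}\kappa^{2-2g-n}.
\]
The constants in all genera can therefore be read from the quantum period.

\begin{itemize}
\item A complete intersection of degrees $a_1,\dots,a_k$ in $\bp^{N+k}$, of index $\rho\geq2$, has quantum period $G(t)=\sum_dt^{\rho d}\prod_j(a_jd)!\,/\,d!^{N+k+1}$ by \cite{Giv}. Stirling's formula gives
\[
T=\rho\prod_ja_j^{a_j/\rho},\qquad\kappa^2=\frac{a_1\cdots a_k}{\rho}\Big(\frac\rho T\Big)^N .
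\]
\item For $\bp^N$ this gives $T=N+1$ and $\kappa^2=1/(N+1)$. Theorem~\ref{th:gamma} with point insertions then agrees with the asymptotics in \cite{NS,Nor}.
\item The cubic threefold has odd cohomology, so its quantum cohomology is nowhere semisimple. Here
\[
F^g_n(t_1,\dots,t_n)\sim(54\sqrt3)^{\,g-1+n/2}\,P^g_n(t_1,\dots,t_n)\prod_{i=1}^n\frac{e^{6\sqrt3\,t_i}}{(2\pi t_i)^{3/2}} .
\]
\end{itemize}

\end{document}
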